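\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\rv}{\mathrm v}
\newcommand{\rb}{\mathrm b}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\medskip\noindent\texttt{Step~#1.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

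\title[Controllability of ideal MHD with arbitrary flux]{Exact controllability of the incompressible ideal MHD system with arbitrary magnetic flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible ideal MHD system in a bounded domain of $\R^n$, $n\geq2$, controlled through a part $\Gamma$ of the boundary. The magnetic flux through any cross section bounded by the uncontrolled wall is conserved, and the known controllability theorems apply only when all these fluxes vanish. We prove that the fluxes are the only obstruction. Namely, if no boundary component is left entirely uncontrolled, then two $H^r$ states, $r>n/2+1$, that can be extended across $\Gamma$ are joined by a solution in any prescribed time if and only if they have the same fluxes. When $\Gamma$ is transversal to the wall, every state can be extended. This removes the zero flux restriction from the theorem of Kukavica and O\.za\'nski and answers a question of Kukavica, Novack, and Vicol. For interior controls, we determine the reachable states and the optimal condition on the control region.
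\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$, let $r>n/2+1$ be a real number, and let $\Omega\subset\R^n$ be a bounded domain of class $H^{\lceil r\rceil+2}$ with outward unit normal $\nu$. Given a Lipschitz subdomain $\Omega'\subset\Omega$, we split its boundary into the controlled part $\Gamma\coloneqq\p\Omega'\cap\Omega$ and the wall $\Sigma\coloneqq\p\Omega'\cap\p\Omega$, and we study the ideal magnetohydrodynamic (MHD) system
\begin{equation}\label{mhd}
\begin{split}
\p_tv+v\cdot\na v-b\cdot\na b+\na p&=0,\\
\p_tb+v\cdot\na b-b\cdot\na v&=0,\\
\dv v=\dv b&=0\qquad\text{in }\Omega',\\
v\cdot\nu=b\cdot\nu&=0\qquad\text{on }\Sigma .
\end{split}
\end{equation}
We ask which states $(v_0,b_0)$ and $(v_1,b_1)$ can be joined in a given time $T$ by a \emph{strong solution}, that is, by a solution with $v,b\in C([0,T];H^r)\cap C^1([0,T];H^{r-1})$. As is customary for inviscid models, nothing is imposed on $\Gamma$, and the control is the trace of the solution there. The initial state and the trace of $(v,b)$ on $\Gamma$ determine the solution; see Section~\ref{sec_nec}.

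For the Euler equations, Coron \cite{C1,C2} in two dimensions and Glass \cite{G} in three dimensions proved that any two states can be joined, provided that $\Gamma$ meets every boundary component. The MHD system has additional invariants. Let
\[
\cZ\coloneqq\{h\in C^1(\overline{\Omega'};\R^n)\colon \curl h=0,\ h=0\text{ near }\overline\Gamma\}.
\]
For each $h\in\cZ$, the integral $\int_{\Omega'}b\cdot h$ is constant in time. We call these integrals the \emph{fluxes} of $b$, since they are smeared versions of the fluxes through hypersurfaces whose boundary lies on the wall. Two states can therefore be joined only if
\begin{equation}\label{flux}
\int_{\Omega'}b_0\cdot h=\int_{\Omega'}b_1\cdot h\qquad\text{for all }h\in\cZ .
\end{equation}

The earlier results either assume that both sides of \eqref{flux} vanish or add a force to the induction equation. Rissel and Wang \cite{RW1} treated a rectangle, with such a force. Kukavica, Novack, and Vicol \cite{KNV} considered the unit square controlled on its vertical sides, where the only flux is $\int b\cdot e_1$. They proved controllability between states of zero flux, and they posed the case of equal nonzero fluxes as an open question. Rissel \cite{R} obtained interior controllability in doubly connected planar domains and boundary controllability in simply connected ones, again for zero flux. He asked whether this restriction can be removed, and what the optimal assumption on the control region is; see \cite[Section~1.1]{R}.

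The closest work is that of Kukavica and O\.za\'nski \cite{KO}. They consider \eqref{mhd} for $n=2,3$, with data that are restrictions of divergence-free fields on $\Omega$ tangent to $\p\Omega$. They transport the magnetic field out of $\Omega'$, piece by piece when $n=3$, and then apply the theorems of Coron and Glass. The statement of \cite[Theorem~1.1]{KO} does not mention fluxes. However, the trajectory constructed there passes through a state with $b=0$, so the argument can apply only when all fluxes vanish, and some condition on the fluxes is unavoidable. For example, let $\Omega$ be an annulus or a solid torus of revolution with angular variable $\vartheta$, and let $\Omega'=\Omega\cap\{0<\vartheta<\pi\}$. The field $b_0=\na\vartheta$ is divergence-free and tangent to $\p\Omega$. It cannot be steered to zero, as one sees by taking $h=\psi(\vartheta)\na\vartheta$ in \eqref{flux}, with $0\leq\psi\in C_c^\infty(0,\pi)$.

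We show that \eqref{flux} is also sufficient. Set
\begin{equation}\label{omega}
\omega\coloneqq\overline\Omega\setminus\overline{\Omega'},\qquad\omega^\circ\coloneqq\omega\cap\Omega .
\end{equation}
For the boundary control problem we assume that $\omega^\circ$ is locally connected along its boundary. This means that each point of $\p\omega^\circ$ has arbitrarily small open neighbourhoods whose intersections with $\omega^\circ$ are connected, and it holds if $\omega^\circ$ is a Lipschitz set. We call a vector field on $\Omega'$ \emph{admissible} if it is the restriction of some $z\in H^r(\Omega)$ such that
\begin{equation}\label{adm}
z\cdot\nu=0\text{ on }\p\Omega\qquad\text{and}\qquad\dv z\in C_c^\infty(\omega^\circ).
\end{equation}
The data in \cite{KO} are those with $\dv z=0$.

\begin{theorem}[Main result: boundary controllability with arbitrary flux]\label{T1}
Suppose that no connected component of $\p\Omega$ is contained in the wall $\Sigma$. Let $T>0$, and let $v_0,b_0,v_1,b_1$ be admissible. Then \eqref{mhd} has a strong solution with
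\begin{equation}\label{ends}
(v,b)(0)=(v_0,b_0)\qquad\text{and}\qquad(v,b)(T)=(v_1,b_1)
\end{equation}
if and only if \eqref{flux} holds. If some component of $\p\Omega$ is contained in $\Sigma$, then there are admissible states which satisfy \eqref{flux} and cannot be joined in any time.
\end{theorem}

Admissibility is automatic when $\Gamma$ is transversal to the wall. This includes every smooth domain controlled on its whole boundary.

\begin{corollary}[Arbitrary data]\label{C1}
Let $\Omega$ be smooth and let $\Omega'=\{x\in\Omega\colon\rho(x)<0\}$, where $\rho\in C^\infty(\overline\Omega)$ and $0$ is a regular value of both $\rho$ and $\rho|_{\p\Omega}$. Then Theorem~\ref{T1} applies to all divergence-free data in $H^r(\Omega')$ whose normal components vanish on $\Sigma$.

In particular, let $\Omega'=(0,1)\times D$ and $\Gamma=\{0,1\}\times D$, where $D\subset\R^{n-1}$ is a smooth bounded domain. Then two such states can be joined in a given time $T>0$ if and only if $\int_{\Omega'}b_0\cdot e_1=\int_{\Omega'}b_1\cdot e_1$.
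\end{corollary}

For $D=(0,1)$, this answers the question from \cite{KNV}. The next theorem answers, for Sobolev data, the two questions of Rissel, who works in H\"older spaces. We denote by $\cH^k$ the space of divergence-free fields in $H^k(\Omega)$ tangent to $\p\Omega$, and by $\cK$ the finite-dimensional space of curl-free elements of $\cH^0$. For any relatively open set $\omega\subset\overline\Omega$, we write $\omega^\circ\coloneqq\omega\cap\Omega$ and
\[
\cK_\omega\coloneqq\{h\in\cK\colon h|_{\omega^\circ}\text{ is a gradient}\}.
\]

\begin{theorem}[Interior controllability]\label{T2}
Let $\omega\subset\overline\Omega$ be a relatively open set that meets every connected component of $\p\Omega$. Given $T>0$ and $v_0,b_0,v_1,b_1\in\cH^r$, the following are equivalent.
\begin{enumerate}
\item[(i)] There are $f\in C([0,T];H^r)$ and $g\in C([0,T];\cH^r)$, supported in a compact subset of $\omega$, for which
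\begin{equation}\label{forced}
\p_tv+v\cdot\na v-b\cdot\na b+\na p=f,\qquad\p_tb+v\cdot\na b-b\cdot\na v=g
\end{equation}
has a strong solution $v,b\in C([0,T];\cH^r)$ satisfying \eqref{ends}.
\item[(ii)] $\int_\Omega(b_1-b_0)\cdot h=0$ for every $h\in\cK_\omega$.
\end{enumerate}
If $\omega$ misses a component of $\p\Omega$, then \textup{(ii)} does not imply \textup{(i)}.
\end{theorem}

For integer $r$, our regularity assumption on $\Omega$ is that of \cite{KO}. We do not cover the endpoint $n=r=2$, which is included there, and we do not claim that the normal traces on $\Gamma$ alone determine the solution. Also, when $\Gamma$ meets the wall tangentially, admissibility remains a hypothesis.

We now describe the proof. A field with nonzero flux cannot be expelled, so the Lorentz force is present at all times and there is no reduction to the Euler equations. We instead control $v$ and $b$ simultaneously. After rescaling, the solution is a small perturbation of $(U,0)$, where $U$ is a flow that takes every particle into $\omega$. We subtract from $b$ a fixed field that carries its fluxes, freeze the coefficients in the quadratic terms, and project the induction equation onto the fields with no flux. This gives a linear system, which we prove to be exactly controllable in $H^r$, with source terms and uniformly with respect to small coefficients in $H^r$. At a fixed point the projection acts trivially, so no artificial pressure or force is left in the induction equation.

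The main difficulty is that the coefficients change the speed of propagation. The solution operator of the linear system is therefore not continuous with respect to them in the operator norm on $H^r$, and controllability does not follow by perturbation. We show in Lemma~\ref{L_loc} that, for localized data, the error is small in $H^r$ \emph{away from} the transported support. The rest of the error is carried into $\omega$, where it can be included in the control. This yields an approximate right inverse of the control map, which we correct by a Neumann series.

Several ingredients are borrowed. The scaling and the flow $U$ come from Coron's return method \cite{C2,C3,G}. Splitting the data by a partition of unity and switching off each piece as it visits $\omega$ is an idea from \cite{CMS}; for magnetic fields, see \cite{RW2,R,KO,LSZ}. The last correction is in the spirit of Russell's derivation of controllability from stabilizability \cite{Ru}.

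The paper is organized as follows. Section~\ref{sec_prelim} collects the elliptic and transport estimates. In Section~\ref{sec_main} we prove a controllability result on $\Omega$ in five steps, which rely on a return flow (Section~\ref{sec_return}) and on the analysis of the linear system (Sections~\ref{sec_wp}--\ref{sec_lin}). In Section~\ref{sec_flux} we deduce the results stated above.

\section{Preliminaries}\label{sec_prelim}

Unless indicated otherwise, norms and integrals are taken over $\Omega$. We call $z$ \emph{tangent} if $z\cdot\nu=0$ on $\p\Omega$. We sum over repeated coordinate indices, and we set $(\curl z)_{ij}\coloneqq\p_jz_i-\p_iz_j$ and $(\dv A)_i\coloneqq\p_jA_{ij}$. We use freely that $H^r\subset C^1(\overline\Omega)$ and that
\[
\|fg\|_{H^k}\lec\|f\|_{H^s}\|g\|_{H^k}\qquad\text{for }s>n/2,\quad 0\leq k\leq s .
\]

Let $\bar r\coloneqq\lceil r\rceil$. As in \cite{CS}, the assumption on $\Omega$ means that $\overline\Omega=\eta(\overline{\Omega_*})$, where $\Omega_*$ is a smooth bounded domain and $\eta$ is a diffeomorphism with $\eta,\eta^{-1}\in H^{\bar r+2}$. Thus $\p\Omega$ is of class $C^3$, there is $d\in H^{\bar r+2}$ with $d=0$ and $\na d\neq0$ on $\p\Omega$, and $\nu$ has an extension in $H^{r+1}(\Omega)$.

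\subsection{The Hodge decomposition}

Let $\cC$ be the space of curl-free fields in $L^2$, and let $\cH^k_0\coloneqq H^k\cap\cC^\perp$. We have the orthogonal decompositions
\[
\cC=\cK\oplus\na H^1,\qquad\cH^0=\cH_0^0\oplus\cK,\qquad L^2=\cH^0\oplus\na H^1 .
\]
We denote by $P$ and $Q$ the orthogonal projections of $L^2$ onto $\cH^0$ and $\cH^0_0$, respectively. Note that $\curl Pz=\curl Qz=\curl z$. By a \emph{potential} we mean an antisymmetric matrix field $A$ with $A\nu=0$ on $\p\Omega$.

\begin{lemma}[Elliptic estimates]\label{L_ell}
\textup{(i)} Let $1\leq k\leq r+1$ and $z\in L^2$. Then
\begin{equation}\label{divcurl}
\|z\|_{H^k}\lec\|\curl z\|_{H^{k-1}}+\|\dv z\|_{H^{k-1}}+\|z\cdot\nu\|_{H^{k-1/2}(\p\Omega)}+\|z\|_{L^2},
\end{equation}
in the sense that $z\in H^k$ whenever the right-hand side is finite.

\textup{(ii)} There is a linear operator $\cA$, bounded from $\cH_0^k$ to $H^{k+1}$ for $0\leq k\leq r$, such that $\cA z$ is a potential and $\dv\cA z=z$.
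\end{lemma}

\begin{proof}
We use two known facts on the smooth domain $\Omega_*$, in which noninteger orders follow by interpolation. The first is Hodge theory with absolute boundary conditions \cite[Chapter~5, Section~9]{Ta}, \cite[Chapters~2--3]{Sc}. On $\Omega_*$, the space $\cK$ is finite-dimensional and consists of smooth fields, $\|Qz\|_{H^k}\lec\|\curl z\|_{H^{k-1}}$ for $k\geq1$, and (ii) holds. The second is regularity for the Neumann problem \cite[Section~3]{CS}. If $\mathsf a\in H^{\bar r+1}(\Omega_*)$ is symmetric and uniformly positive definite, and $\theta\in H^1(\Omega_*)$ solves $\dv(\mathsf a\na\theta)=\sigma$ with conormal derivative $\kappa$, then
\[
\|\na\theta\|_{H^k(\Omega_*)}\lec\|\sigma\|_{H^{k-1}(\Omega_*)}+\|\kappa\|_{H^{k-1/2}(\p\Omega_*)},\qquad1\leq k\leq\bar r+1 .
\]

Pulling back differential forms by $\eta^{\pm1}$ preserves $H^k$ for $0\leq k\leq r+1$ and commutes with the exterior derivative. View $z$ as a $1$-form, decompose its pullback on $\Omega_*$, and return to $\Omega$. This gives $z=z'+\na\theta$, where $\|z'\|_{H^k}\lec\|\curl z\|_{H^{k-1}}+\|z\|_{L^2}$. Since $\Delta\theta=\dv(z-z')$ and $\p_\nu\theta=(z-z')\cdot\nu$, the second fact, applied to $\theta\circ\eta$, gives (i).

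For (ii), view $z$ as an $(n-1)$-form and a potential as an $(n-2)$-form whose restriction to the boundary vanishes. The space $\cH_0^k$ then consists of the $(n-1)$-forms that annihilate all closed $1$-forms. It is thus preserved by pullback, and (ii) carries over from $\Omega_*$.
\end{proof}

By \eqref{divcurl}, $\cK$ is a finite-dimensional subspace of $H^{r+1}\subset C^2(\overline\Omega)$, and $P,Q$ are bounded on $H^k$ for $1\leq k\leq r+1$. If $A\in H^{k+1}$ is a potential, then $\int\dv A\cdot h=-\frac12\int A:\curl h$ for $h\in H^1$. Since $\cC\cap H^1$ is dense in $\cC$, it follows that $\dv A\in\cH_0^k$. In particular, if $v,b\in H^r$ are tangent, then $(b\wedge v)_{ij}\coloneqq b_iv_j-v_ib_j$ is a potential, so
\begin{equation}\label{wedge}
\dv(b\wedge v)=v\cdot\na b-b\cdot\na v+b\dv v-v\dv b\in\cH_0^{r-1}.
\end{equation}

We also need the classical pressure estimate \cite{BB,T1} in the following form.

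\begin{lemma}\label{L_comm}
If $a\in H^r$ is tangent and $z\in\cH^r$, then
\[
\|(I-P)(a\cdot\na z)\|_{H^r}+\|(I-Q)(a\cdot\na z)\|_{H^r}\lec\|a\|_{H^r}\|z\|_{H^r}.
\]
\end{lemma}

\begin{proof}
Both fields are curl-free and have divergence $\p_ia_j\p_jz_i\in H^{r-1}$. Their normal trace is $(a\cdot\na z)\cdot\nu=-(a\cdot\na\nu)\cdot z\in H^{r-1/2}(\p\Omega)$, because $a$ and $z$ are tangent. Apply \eqref{divcurl}.
\end{proof}

\subsection{Transport equations}

\begin{lemma}\label{L_tr}
Let $s>n/2+1$ and $0\leq k\leq s$, and let $a\in L^\infty(0,1;H^s)$ be tangent. Given $z(t_0)\in H^k$ and $F\in L^1(0,1;H^k)$, the equation $\p_tz+a\cdot\na z=F$ has a unique solution $z\in C([0,1];H^k)$, and
\[
\|z(t)\|_{H^k}\leq C\Big(\|z(t_0)\|_{H^k}+\Big|\int_{t_0}^t\|F\|_{H^k}\Big|\Big),
\]
where $C$ depends only on $\Omega$, $s$, and a bound on $\|a\|_{L^\infty H^s}$.
\end{lemma}

\begin{proof}
The flow of $a$ preserves $\Omega$, so the solution is given by the method of characteristics and is the restriction of the solution on $\R^n$ with extended data. The case $k=s$ is then \cite[Theorem~3.19]{BCD}, the case $k=0$ is a change of variables, and the other cases follow by interpolation.
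\end{proof}

\section{Controllability on the ambient domain}\label{sec_main}

Throughout this section, $\omega\subset\overline\Omega$ is any relatively open set that meets every component of $\p\Omega$. Implicit constants depend only on $\Omega$, $\omega$, $r$, and on objects chosen in terms of them. The sufficiency parts of both theorems will follow from the next statement.

\begin{proposition}\label{P}
Let $T>0$, and let $v_0,b_0,v_1,b_1\in H^r$ be tangent fields with divergences in $C_c^\infty(\Omega)$. Suppose that
\begin{equation}\label{hyp}
b_1-b_0-\varphi\in\cH_0^r\qquad\text{for some }\varphi\in C_c^\infty(\omega^\circ;\R^n).
\end{equation}
Then there exist $f\in C([0,T];H^r)$ and $g\in C([0,T];\cH_0^r)$, supported in a compact subset of $\omega$, and tangent fields $v,b\in C([0,T];H^r)\cap C^1([0,T];H^{r-1})$, which satisfy \eqref{ends} and
\begin{equation}\label{ext}
\begin{split}
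\p_tv+v\cdot\na v-b\cdot\na b+\na p&=f,\\
\p_tb+\dv(b\wedge v)&=g+\varphi/T,\\
\dv v&=(1-t/T)\dv v_0+(t/T)\dv v_1,\\
\dv b&=(1-t/T)\dv b_0+(t/T)\dv b_1 .
\end{split}
\end{equation}
\end{proposition}

We prove the proposition in five steps. The lemmas stated along the way are proved in the subsections that follow.

\step{1} (Scaling) Let
\[
\delta\coloneqq\|\varphi\|_{H^{r+1}}+\sum_{i=0,1}\big(\|(v_i,b_i)\|_{H^r}+\|(\dv v_i,\dv b_i)\|_{H^r}\big).
\]
It suffices to find $\delta_0=\delta_0(\Omega,\omega,r)>0$ such that the claim holds for $T=1$ and $\delta\leq\delta_0$, with $f$ and $g$ vanishing near $t=0$ and $t=1$.

Indeed, given general data, let $J\in\mathbb N$, $\lambda\coloneqq T/J$, and $z^j\coloneqq(1-j/J)(v_0,b_0)+(j/J)(v_1,b_1)$. If $J$ is large, then for each $j=0,\dots,J-1$ the small data result applies to the states $\lambda z^j$, $\lambda z^{j+1}$ and the field $\lambda\varphi/J$. Replace the resulting solution by $\lambda^{-1}(v,b)(x,t/\lambda-j)$, and rescale $p,f,g$ in the same way with the factor $\lambda^{-2}$. We obtain a solution on $[j\lambda,(j+1)\lambda]$ which joins $z^j$ to $z^{j+1}$, and in which $\lambda\varphi/J$ has become $\varphi/T$. These solutions fit together to give \eqref{ext}. The time derivatives are continuous at the junctions, since the equations determine $\p_tb$ and $\p_tPv$, while $(I-P)v$ is affine in $t$.

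\step{2} (The return flow) We fix a divergence-free flow that takes each particle into $\omega$ and is irrotational outside $\omega$.

\begin{lemma}[Return flow]\label{L_ret}
There exist a compact set $K\subset\omega$, a cover of $\overline\Omega$ by relatively open sets $O_1,\dots,O_M$, nonempty open intervals $I_1,\dots,I_M$ with closures in $(0,1)$, and a field $\phi\in C_c^\infty(\omega^\circ\times(0,1);\R^n)$, such that the flow $\Phi_t$ of $U\coloneqq P\phi$, with $\Phi_0=\mathrm{id}$, satisfies
\begin{equation}\label{flush}
\Phi_t(O_m)\subset K\qquad\text{for }t\in I_m,\quad m=1,\dots,M .
\end{equation}
\end{lemma}

Note that $U\in C^\infty([0,1];\cH^{r+1})$, that $\curl U=\curl\phi$, and that $U$ vanishes near $t=0$ and $t=1$.

\step{3} (The linear system) We write pairs of vector fields as $w=(w^\rv,w^\rb)$, and we set
\[
X^k\coloneqq\cH^k\times\cH_0^k,\qquad\Pi w\coloneqq(Pw^\rv,Qw^\rb).
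\]
By a \emph{coefficient} we mean a pair of tangent fields $a\in C([0,1];L^2)$ with $|a|\coloneqq\sup_t\|a(t)\|_{H^r}\leq1$. Define
\begin{align*}
Lw&\coloneqq\big(U\cdot\na w^\rv+w^\rv_j\na U_j,\ \ U\cdot\na w^\rb-w^\rb\cdot\na U\big),\\
N_aw&\coloneqq\big(a^\rv\cdot\na w^\rv-a^\rb\cdot\na w^\rb,\ \ a^\rv\cdot\na w^\rb-a^\rb\cdot\na w^\rv\big),
\end{align*}
and consider the system
\begin{equation}\label{lin}
\p_tw+\Pi(L+N_a)w=F .
\end{equation}

\begin{lemma}[Well-posedness]\label{L_wp}
Given a coefficient $a$, $s\in[0,1]$, $w(s)\in X^r$, and $F\in L^\infty(0,1;X^r)$, the system \eqref{lin} has a unique solution $w\in C([0,1];X^r)$, and
\begin{equation}\label{est}
\sup_t\|w(t)\|_{H^k}\lec\|w(s)\|_{H^k}+\int_0^1\|F\|_{H^k}\dd t,\qquad k\in\{0,r\}.
\end{equation}
For $k=0$, the estimate holds for any solution $w\in C([0,1];X^r)$ with $F\in L^\infty(0,1;L^2)$.
\end{lemma}

By a \emph{control} we mean a pair $G\in C([0,1];H^r\times\cH_0^r)$ which is supported in $K$ and vanishes for $t\notin\bigcup_mI_m$.

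\begin{lemma}[Controllability of the linear system]\label{L_lin}
There is $\varepsilon_0\in(0,1]$ with the following property. To each coefficient $a$ with $|a|\leq\varepsilon_0$, each $w_0,w_1\in X^r$, and each $F\in L^\infty(0,1;X^r)$, one can assign a control $G$ such that the solution of
\begin{equation}\label{linc}
\p_tw+\Pi(L+N_a)w=F+\Pi G,\qquad w(0)=w_0,
\end{equation}
satisfies $w(1)=w_1$ and
\[
\sup_t\|w(t)\|_{H^r}\lec\|w_0\|_{H^r}+\|w_1\|_{H^r}+\|F\|_{L^\infty H^r}.
\]
The same bound holds for $G$. Moreover, if $w_0,w_1$ are fixed and $(a_k,F_k)\to(a,F)$ in $C([0,1];L^2)$, where $|a_k|\leq\varepsilon_0$ and $F_k$ is bounded in $L^\infty(0,1;X^r)$, then the corresponding solutions converge to $w$ in $C([0,1];L^2)$.
\end{lemma}

\step{4} (The fixed point) We separate the part of the state that the control $G$ cannot change by setting
\[
Z(t)\coloneqq\big((I-P)((1-t)v_0+tv_1),\ (I-Q)b_0+t\varphi\big).
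\]
The fields $(I-P)v_i$ and $(I-Q)b_0$ are tangent and curl-free, so \eqref{divcurl} gives $\|Z(t)\|_{H^{r+1}}\leq C_0\delta$. The divergences of $Z^\rv$ and $Z^\rb$ are those prescribed in \eqref{ext}. By \eqref{hyp}, the pairs
\[
w_0\coloneqq(v_0,b_0)-Z(0)=(Pv_0,Qb_0),\qquad w_1\coloneqq(v_1,b_1)-Z(1)=(Pv_1,\ Qb_0+b_1-b_0-\varphi)
\]
belong to $X^r$, with norms $\lec\delta$. For a coefficient $a$, let
\[
D_a\coloneqq\big(0,\ a^\rb\dv Z^\rv-(U+a^\rv)\dv Z^\rb\big),\qquad F_a\coloneqq-\Pi\big((L+N_a)Z+D_a\big).
\]
Since $U$ and $Z$ are in $H^{r+1}$, we have $\|F_a\|_{L^\infty H^r}\lec\delta$, and the map $a\mapsto F_a$ is continuous in $C([0,1];L^2)$. Hence there is a constant $C_1$ such that, whenever $|a|\leq\varepsilon_0$, the solution given by Lemma~\ref{L_lin} with $F=F_a$ satisfies $\sup_t\|w(t)\|_{H^r}\leq C_1\delta$. We take $\delta_0\coloneqq\varepsilon_0/(C_0+C_1)$.

The set
\[
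\mathcal B\coloneqq\{\tilde w\in C([0,1];L^2)\colon\tilde w(t)\in X^r\text{ and }\|\tilde w(t)\|_{H^r}\leq C_1\delta\text{ for all }t\}
\]
is nonempty, convex, and closed in $C([0,1];L^2)$. For $\tilde w\in\mathcal B$, the coefficient $a=Z+\tilde w$ satisfies $|a|\leq\varepsilon_0$, and Lemma~\ref{L_lin} defines a continuous map $\tilde w\mapsto w$ from $\mathcal B$ to itself. By \eqref{linc}, $\p_tw$ is bounded in $L^\infty(0,1;L^2)$ uniformly in $\tilde w$. The range of the map is therefore relatively compact, by the Rellich and Arzel\`a--Ascoli theorems, and Schauder's theorem provides a fixed point $w$. It belongs to $C([0,1];X^r)$, and $z\coloneqq Z+w$ satisfies
\begin{equation}\label{fixed}
\p_tw+\Pi\big((L+N_z)z+D_z\big)=\Pi G
\end{equation}
for some control $G$. In particular, $z\in C^1([0,1];H^{r-1})$.

\step{5} (Recovering the MHD system) Let $v\coloneqq U+z^\rv$ and $b\coloneqq z^\rb$. These fields are tangent, they satisfy \eqref{ends}, and $\dv v=\dv Z^\rv$, $\dv b=\dv Z^\rb$. By \eqref{wedge},
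\[
\big((L+N_z)z+D_z\big)^\rb=\dv(b\wedge v)\in\cH_0^{r-1}.
\]
Thus $Q$ may be omitted from the second component of \eqref{fixed}. Since $\p_tZ^\rb=\varphi$, we obtain the second equation in \eqref{ext} with $g\coloneqq G^\rb$.

For the first equation, the identity $u\cdot\na U=u_j\na U_j+(\curl\phi)u$, used for $u=U$ and for $u=z^\rv$, gives
\[
\p_tv+v\cdot\na v-b\cdot\na b=\p_tw^\rv+\big((L+N_z)z\big)^\rv+\p_tU+(\curl\phi)v+\p_tZ^\rv+\tfrac12\na|U|^2 .
\]
The last two terms and $\p_tU-\p_t\phi$ are gradients. Hence the first component of \eqref{fixed} yields the first equation in \eqref{ext} with
\[
f\coloneqq G^\rv+\p_t\phi+(\curl\phi)v .
\]
Both $f$ and $g$ have the required regularity and support. This proves Proposition~\ref{P}, up to the three lemmas.

\subsection{Construction of the return flow}\label{sec_return}

Here we prove Lemma~\ref{L_ret}. The argument adapts the duality method of Coron \cite{C3} and Glass \cite{G}. Let
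\[
\mathcal V\coloneqq\{P\phi\colon\phi\in C_c^\infty(\omega^\circ;\R^n)\},
\]
which is a vector space of tangent $C^2$ fields. Set $E_x\coloneqq\R^n$ for $x\in\Omega$ and $E_x\coloneqq T_x\p\Omega$ for $x\in\p\Omega$. We claim that
\begin{equation}\label{span}
\{V(x)\colon V\in\mathcal V\}=E_x\qquad\text{for every }x\in\overline\Omega .
\end{equation}

Suppose that $e\in E_x$ is orthogonal to the left-hand side. Fix $q\in(n,\infty)$. For $\sigma\in L^q$ with zero mean, the problem $\Delta\theta=\sigma$, $\p_\nu\theta=0$ has a solution with $\|\theta\|_{W^{2,q}}\lec\|\sigma\|_{L^q}$, unique up to a constant; see \cite[Section~2.4]{Gr}. Since $W^{2,q}\subset C^1(\overline\Omega)$, there is $\psi\in L^{q/(q-1)}$ such that
\begin{equation}\label{dual}
e\cdot\na\theta(x)=\int\psi\,\Delta\theta\qquad\text{for all }\theta\in W^{2,q}\text{ with }\p_\nu\theta=0 .
\end{equation}
Taking $\theta\in C_c^\infty(\Omega\setminus\{x\})$ shows that $\psi$ is harmonic in the connected set $\Omega\setminus\{x\}$. If $\phi\in C_c^\infty(\omega^\circ\setminus\{x\};\R^n)$, then $P\phi=\phi-\na\theta$ with $\Delta\theta=\dv\phi$ and $\p_\nu\theta=0$, so that
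\[
\int\psi\dv\phi=-e\cdot P\phi(x)=0 .
\]
Thus $\na\psi=0$ in $\omega^\circ\setminus\{x\}$, and $\psi$ is constant by analyticity. Consequently, both sides of \eqref{dual} vanish for all such $\theta$. Now take $\theta(y)=e\cdot y-d(y)\mu(y)$, where $\mu\in C^2(\overline\Omega)$ equals $e\cdot\na d/|\na d|^2$ near $\p\Omega$ and, if $x\in\Omega$, vanishes near $x$. Then $\na\theta=e-(e\cdot\nu)\nu$ on $\p\Omega$ and $\na\theta(x)=e$. Hence $e=0$, which proves \eqref{span}.

Call two points equivalent if one is mapped to the other by a finite composition of time-one flows of elements of $\mathcal V$. By \eqref{span} and the inverse function theorem, the class of $x$ is open in $\Omega$ if $x\in\Omega$, and it is open in $\p\Omega$ if $x\in\p\Omega$. The classes are therefore $\Omega$ and the components of $\p\Omega$, and each of them meets $\omega$. By compactness, there are a relatively open cover $O_1,\dots,O_M$ of $\overline\Omega$ and such compositions $\Psi_1,\dots,\Psi_M$ for which $K\coloneqq\bigcup_m\Psi_m(\overline{O_m})$ is contained in $\omega$.

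If $\beta$ is a smooth bump function with integral $\pm1$, then the field $\beta(t)V(x)$ generates the time-one flow of $\pm V$. For $m=1,\dots,M$ in turn, we use such bump functions to run the flows that form $\Psi_m$, then pause on an interval $I_m$, and then undo the flows in the reverse order. This defines $\phi$ so that $\Phi_t=\Psi_m$ for $t\in I_m$, and \eqref{flush} follows. \qed

\subsection{Well-posedness of the linear system}\label{sec_wp}

Here we prove Lemma~\ref{L_wp}. The operator $\cT_a\coloneqq U\cdot\na+N_a$ is diagonal in the Elsasser variables $w^\pm\coloneqq w^\rv\pm w^\rb$, namely
\begin{equation}\label{els}
(\cT_aw)^\pm=(U+a^\rv\mp a^\rb)\cdot\na w^\pm .
\end{equation}
Thus Lemma~\ref{L_tr} applies to $\p_t+\cT_a$. Integrating by parts, we also get
\begin{equation}\label{skew}
\Big|\int\cT_aw\cdot w\Big|\lec\|w\|_{L^2}^2\qquad\text{for all }w\in H^1 .
\end{equation}
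The operator $L-U\cdot\na$ is multiplication by a matrix with entries in $H^r$, and $\Pi$ is an orthogonal projection. Hence testing \eqref{lin} with $w$ gives \eqref{est} for $k=0$, as well as uniqueness.

For $w\in X^r$ we have
\[
\Pi(L+N_a)w=\cT_aw+Rw,\qquad Rw\coloneqq\Pi(L-U\cdot\na)w-(I-\Pi)\cT_aw ,
\]
and $\|Rw\|_{H^r}\lec\|w\|_{H^r}$ by Lemma~\ref{L_comm}. Lemma~\ref{L_tr} and Picard iteration therefore give a solution $w\in C([0,1];H^r)$ of
\[
\p_tw+\cT_aw+R\Pi w=F
\]
with the given value at time $s$, and Gr\"onwall's inequality gives \eqref{est} for $k=r$. Applying $I-\Pi$, we find that $w'\coloneqq(I-\Pi)w$ satisfies $\p_tw'+(I-\Pi)\cT_aw'=0$ and $w'(s)=0$. By \eqref{skew}, $w'=0$. Thus $w$ takes values in $X^r$ and solves \eqref{lin}. \qed

\medskip
We denote by $S_a(t,s)$, where $t,s\in[0,1]$, the solution operator of \eqref{lin} with $F=0$. These operators are uniformly bounded on $X^r$, for both the $H^r$ and the $L^2$ norm. They are strongly continuous in $t$, and hence also in $s$, since $S_a(t,s)=S_a(s,t)^{-1}$. The solution of \eqref{lin} is
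\begin{equation}\label{duh}
w(t)=S_a(t,0)\Big(w(0)+\int_0^tS_a(0,s)F(s)\dd s\Big).
\end{equation}
Applying \eqref{est} with $k=0$ to a difference of two solutions, we also obtain
\begin{equation}\label{dep}
\|S_a(t,s)\xi-S_{a'}(t,s)\xi\|_{L^2}\lec\|a-a'\|_{L^\infty L^2}\|\xi\|_{H^r}.
\end{equation}

\subsection{The localization estimate}\label{sec_loc}

Fix a smooth partition of unity $\{\chi_m\}$ on $\overline\Omega$ with $\supp\chi_m\subset O_m$. Choose $\zeta_m^0\in C^\infty(\overline\Omega)$ which vanishes near $\supp\chi_m$ and satisfies $\supp(1-\zeta_m^0)\subset O_m$. Let $\zeta_m(t)\coloneqq\zeta_m^0\circ\Phi_t^{-1}$. Then $(\p_t+U\cdot\na)\zeta_m=0$, and $\zeta_m\in C([0,1];H^{r+1})$ by Lemma~\ref{L_tr}.

We split $\xi\in X^r$ into the pieces
\begin{equation}\label{pieces}
\xi_m\coloneqq\big(\chi_m\xi^\rv,\ \dv(\chi_m\cA\xi^\rb)\big)\in H^r\times\cH_0^r,\qquad\text{so that}\qquad\xi=\sum_m\Pi\xi_m .
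\end{equation}
We evolve each piece in two ways. First, let $\bar w_m$ solve the local equation
\[
\p_t\bar w_m+L\bar w_m=0,\qquad\bar w_m(0)=\xi_m .
\]
By Lemma~\ref{L_tr}, we have $\bar w_m\in C([0,1];H^r)$ and $\|\bar w_m(t)\|_{H^k}\lec\|\xi\|_{H^k}$ for $k\in\{0,r\}$. The equation is a linear ODE along the trajectories of $U$, so
\begin{equation}\label{supp}
\supp\bar w_m(t)\subset\Phi_t(\supp\chi_m).
\end{equation}
Second, given a coefficient $a$, let
\[
w_m(t)\coloneqq S_a(t,0)\Pi\xi_m,\qquad y_m\coloneqq w_m-\Pi\bar w_m .
\]
The difference $y_m$ is bounded in $H^r$, but it need not be small there. The next lemma shows that it is small after multiplication by $\zeta_m$.

\begin{lemma}[Localization]\label{L_loc}
We have $\bar w_m^\rb(t)\in\cH_0^r$ for all $t$, and
\[
\sup_t\big(\|y_m\|_{H^{r-1}}+\|\zeta_my_m\|_{H^r}\big)\lec|a|^{1/r}\|\xi\|_{H^r}.
\]
\end{lemma}

\begin{proof}
We drop the index $m$ from $\bar w_m,w_m,y_m,\zeta_m$, and we assume that $\|\xi\|_{H^r}=1$. Then $\bar w$, $w$, and $y$ are bounded in $H^r$.

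We have $\bar w^\rb(\Phi_t(x),t)=\na\Phi_t(x)\xi_m^\rb(x)$, and $\Phi_t$ preserves volume. Hence, for $h\in\cC$,
\[
\int\bar w^\rb(t)\cdot h=\int\xi_m^\rb\cdot(\na\Phi_t)^T(h\circ\Phi_t)=0,
\]
because the pullback $(\na\Phi_t)^T(h\circ\Phi_t)$ is again curl-free. This proves the first claim. It follows that $\bar w-\Pi\bar w=(\na\theta,0)$ for some $\theta$. Since $L(\na\theta,0)=(\na(U\cdot\na\theta),0)$ is annihilated by $\Pi$, the pair $\Pi\bar w$ solves \eqref{lin} with $a=0$ and $F=0$. Therefore
\begin{equation}\label{yeq}
\p_ty+\Pi Ly+\Pi N_aw=0,\qquad y(0)=0 .
\end{equation}
This is \eqref{lin} for $y$ with $F=-\Pi N_a\Pi\bar w$, so \eqref{est} gives $\|y\|_{L^2}\lec|a|$. By interpolation,
\begin{equation}\label{low}
\|y\|_{H^{r-1}}\lec\|y\|_{L^2}^{1/r}\|y\|_{H^r}^{1-1/r}\lec|a|^{1/r}.
\end{equation}

To estimate the top order, we take the curl of each component. By \eqref{supp}, $\zeta\curl\Pi\bar w=\zeta\curl\bar w=0$. Hence
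\[
\Xi\coloneqq\zeta\curl y=\zeta\curl w .
\]
The components of $\zeta y$ are tangent and those of $y$ are divergence-free, so \eqref{divcurl} gives
\begin{equation}\label{cut}
\|\zeta y\|_{H^r}+\|\zeta\na y\|_{H^{r-1}}\lec\|\Xi\|_{H^{r-1}}+\|y\|_{H^{r-1}}.
\end{equation}
Writing $*$ for bilinear expressions with constant coefficients, we have
\begin{align*}
\curl(Ly)&=U\cdot\na\curl y+\na U*\na y+\na^2U*y,\\
\zeta\curl(N_aw)&=N_a\Xi+a*\na\zeta*\na w+\zeta\na a*\na w .
\end{align*}
Now take the curl of \eqref{yeq}, which removes $\Pi$, and multiply by $\zeta$. Since $\zeta$ is transported by $U$, we obtain
\[
\p_t\Xi+\cT_a\Xi=\na U*\zeta\na y+\zeta\na^2U*y+a*\na\zeta*\na w+\zeta\na a*\na w,\qquad\Xi(0)=0 .
\]
The space $H^{r-1}$ is an algebra, and $U,\zeta\in C([0,1];H^{r+1})$. By \eqref{low} and \eqref{cut}, the $H^{r-1}$ norm of the right-hand side is thus
\[
\lec\|\zeta\na y\|_{H^{r-1}}+\|y\|_{H^{r-1}}+|a|\lec\|\Xi\|_{H^{r-1}}+|a|^{1/r}.
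\]
Using \eqref{els}, Lemma~\ref{L_tr} with $k=r-1$, and Gr\"onwall's inequality, we get $\|\Xi\|_{H^{r-1}}\lec|a|^{1/r}$. The lemma follows from \eqref{low} and \eqref{cut}.
\end{proof}

\subsection{Controllability of the linear system}\label{sec_lin}

Here we prove Lemma~\ref{L_lin}. For a control $G$, set
\[
\Lambda_aG\coloneqq\int_0^1S_a(0,t)\Pi G(t)\dd t\in X^r .
\]
By \eqref{duh}, the solution of \eqref{linc} satisfies $w(1)=w_1$ if and only if
\begin{equation}\label{moment}
\Lambda_aG=\xi_*\coloneqq S_a(0,1)w_1-w_0-\int_0^1S_a(0,t)F(t)\dd t .
\end{equation}

We construct an approximate right inverse of $\Lambda_a$. Given $\xi\in X^r$, and with the notation of Section~\ref{sec_loc}, let
\[
G_m\coloneqq\bar w_m+\Big((1-\zeta_m)y_m^\rv,\ \dv\big((1-\zeta_m)\cA y_m^\rb\big)\Big).
\]
Since $(1-\zeta_m)\cA y_m^\rb$ is a potential in $H^{r+1}$, we have $G_m\in C([0,1];H^r\times\cH_0^r)$, with norm $\lec\|\xi\|_{H^r}$. By \eqref{supp} and the choice of $\zeta_m$, the support of $G_m(t)$ lies in $\Phi_t(O_m)$, and hence in $K$ for $t\in I_m$. Moreover,
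\[
w_m-\Pi G_m=\big(P(\zeta_my_m^\rv),\ \dv(\zeta_m\cA y_m^\rb)\big)=\big(P(\zeta_my_m^\rv),\ \zeta_my_m^\rb+(\cA y_m^\rb)\na\zeta_m\big).
\]
As $\|\cA y_m^\rb\|_{H^r}\lec\|y_m\|_{H^{r-1}}$, Lemma~\ref{L_loc} gives
\begin{equation}\label{err}
\|w_m-\Pi G_m\|_{H^r}\lec|a|^{1/r}\|\xi\|_{H^r}.
\end{equation}

Fix $\beta_m\in C_c^\infty(I_m)$ with $\int\beta_m=1$, and define the control
\[
\cG_a\xi\coloneqq\sum_m\beta_m(t)G_m ,
\]
which depends linearly on $\xi$. Since $S_a(0,t)w_m(t)=\Pi\xi_m$ for all $t$, \eqref{pieces} implies that
\[
\xi-\Lambda_a\cG_a\xi=\sum_m\int_0^1\beta_m(t)S_a(0,t)(w_m-\Pi G_m)(t)\dd t .
\]
By \eqref{err}, the norm of $I-\Lambda_a\cG_a$ on $X^r$ is at most $C|a|^{1/r}$. We choose $\varepsilon_0$ so that $C\varepsilon_0^{1/r}\leq1/2$. Then $\Lambda_a\cG_a$ is invertible on $X^r$, with inverse of norm at most $2$, and
\[
G\coloneqq\cG_a\xi,\qquad\xi\coloneqq(\Lambda_a\cG_a)^{-1}\xi_*,
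\]
solves \eqref{moment}. The bounds on $G$ and $w$ follow from \eqref{est}.

It remains to prove continuity. Let $\xi^k$ and $\xi_*^k$ correspond to $(a_k,F_k)$. Both sequences are bounded in $X^r$, and $\xi_*^k\to\xi_*$ in $L^2$ by \eqref{dep}. Suppose that a subsequence of $\xi^k$ converges in $L^2$ to $\xi'\in X^r$. The operator $\cG_a$ is built from $S_a$ and from operators which are bounded in $L^2$ and do not depend on $a$. Thus, along this subsequence, \eqref{dep} gives $\cG_{a_k}\xi^k\to\cG_a\xi'$ in $C([0,1];L^2)$, and then $\Lambda_a\cG_a\xi'=\xi_*$. Hence $\xi'=\xi$. By Rellich's theorem the whole sequence $\xi^k$ converges to $\xi$ in $L^2$, so the controls converge in $C([0,1];L^2)$. The convergence of the solutions follows from \eqref{duh} and \eqref{dep}. \qed

\section{The flux condition}\label{sec_flux}

We now prove Theorems~\ref{T1} and~\ref{T2} and Corollary~\ref{C1}.

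\subsection{Necessity and uniqueness}\label{sec_nec}

Let $(v,b)$ be a strong solution of \eqref{mhd}, and let $h\in\cZ$. The outward normal $\nu'$ of $\Omega'$ equals $\nu$ almost everywhere on $\Sigma$. Since $\p_tb=-\dv(b\wedge v)$, we have
\[
\frac{\mathrm d}{\mathrm dt}\int_{\Omega'}b\cdot h=\frac12\int_{\Omega'}(b\wedge v):\curl h-\int_{\p\Omega'}\big((v\cdot\nu')b-(b\cdot\nu')v\big)\cdot h=0 .
\]
Thus \eqref{flux} is necessary.

Next, let $(v,b)$ be as in Theorem~\ref{T2}(i), and let $h\in\cK_\omega$, with $h=\na\psi$ in $\omega^\circ$. Take $\chi\in C^\infty(\overline\Omega)$ supported in $\omega$ and equal to $1$ near the support of $g$. Then $\chi\psi\in H^1(\Omega)$, and \eqref{wedge} gives
\[
\frac{\mathrm d}{\mathrm dt}\int b\cdot h=\int g\cdot h=\int g\cdot\na(\chi\psi)=0 .
\]
Hence (i) implies (ii).

Suppose now that a component $\Sigma_0$ of $\p\Omega$ does not meet $\omega$. In the setting of \eqref{omega}, this is equivalent to $\Sigma_0\subset\Sigma$. For both \eqref{mhd} and \eqref{forced}, the trajectories of $v$ that start on $\Sigma_0$ remain there, and along them $b$ solves the linear ODE $\dot b=b\cdot\na v$. Thus $b_0=0$ forces $b=0$ on $\Sigma_0$ at all times. Let $A$ be a constant antisymmetric matrix such that
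\[
b_1\coloneqq\dv(dA)=A\na d
\]
does not vanish identically on $\Sigma_0$. Since $dA=0$ on $\p\Omega$, we have $b_1\in\cH_0^r$, and $\int_{\Omega'}b_1\cdot h=0$ for all $h\in\cZ$. The states $(0,0)$ and $(0,b_1)$ thus satisfy \eqref{flux} and (ii), but they cannot be joined. This proves the last claims of both theorems.

Finally, let $(u,\beta)$ be the difference of two strong solutions of \eqref{mhd} with the same initial state and the same trace on $\Gamma$, and let $\pi$ be the difference of the pressures. The boundary terms in the $L^2$ estimate for $(u,\beta)$ are multiples of
\[
(v\cdot\nu')(|u|^2+|\beta|^2),\qquad(b\cdot\nu')\,u\cdot\beta,\qquad\pi\,u\cdot\nu' .
\]
They vanish on both $\Gamma$ and $\Sigma$, so $u=\beta=0$ by Gr\"onwall's inequality. In the same way, the solution of \eqref{forced} is determined by its initial state and by $f,g$.

\subsection{Sufficiency}\label{sec_suff}

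We first treat Theorem~\ref{T2}.

\begin{lemma}\label{L_int}
Let $\omega\subset\overline\Omega$ be relatively open. If $z\in\cH^r$ is orthogonal to $\cK_\omega$, then $z-\varphi\in\cH_0^r$ for some divergence-free $\varphi\in C_c^\infty(\omega^\circ;\R^n)$.
\end{lemma}

\begin{proof}
By de~Rham's theorem \cite[Chapter~I, Proposition~1.1]{T2}, a field $h\in\cK$ is orthogonal to all such $\varphi$ exactly when $h\in\cK_\omega$. Since $\cK$ is finite-dimensional, the orthogonal projections of these $\varphi$ onto $\cK$ fill the orthogonal complement of $\cK_\omega$ in $\cK$. We choose $\varphi$ with the same projection as $z$.
\end{proof}

If (ii) holds in Theorem~\ref{T2}, then the lemma gives \eqref{hyp} with $\dv\varphi=0$. Proposition~\ref{P} and \eqref{wedge} now yield (i), with the magnetic control $g+\varphi/T$. This completes the proof of Theorem~\ref{T2}.

For Theorem~\ref{T1}, let $\omega$ be given by \eqref{omega}. It meets every component of $\p\Omega$ by assumption. Since $\Omega'$ is Lipschitz, $\Gamma$ has measure zero and $\overline\Gamma\subset\overline{\omega^\circ}$.

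\begin{lemma}\label{L_prim}
Let $h\in\cK$, and suppose that $h=\na\psi$ in $\omega^\circ$. Then $\psi$ has an extension $\tilde\psi\in C^2(\overline\Omega)$ with $\na\tilde\psi=h$ near $\overline{\omega^\circ}$. In particular, the restriction of $h-\na\tilde\psi$ to $\overline{\Omega'}$ belongs to $\cZ$.
\end{lemma}

\begin{proof}
Cover $\overline{\omega^\circ}$ by finitely many open sets $B_i$ such that $B_i\cap\omega^\circ$ is nonempty and connected, and $h=\na\psi_i$ on $B_i\cap\overline\Omega$ for some $\psi_i\in C^2$. Adding constants, we may assume that $\psi_i=\psi$ on $B_i\cap\omega^\circ$. If $x\in\overline{\omega^\circ}\cap B_i\cap B_j$, then $\psi_i-\psi_j$ is constant near $x$ and vanishes at points arbitrarily close to $x$. Thus $\psi_i=\psi_j$ near $x$. We set $\tilde\psi\coloneqq\sum_i\chi_i\psi_i$, where $\chi_i\in C_c^\infty(B_i)$ and $\sum_i\chi_i=1$ near $\overline{\omega^\circ}$.
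\end{proof}

Assume \eqref{flux}. Extend the four fields to $\Omega$ as in \eqref{adm}, and set $z\coloneqq b_1-b_0$. We verify \eqref{hyp} in two steps.

\step{1} (The divergence) Let $O$ be a component of $\omega^\circ$. Apply Lemma~\ref{L_prim} with $h=0$ and with $\psi$ the indicator function of $O$. By \eqref{flux},
\[
0=\int_{\Omega'}z\cdot\na\tilde\psi=\int_\Omega z\cdot\na\tilde\psi=-\int_O\dv z .
\]
A function in $C_c^\infty(O)$ with zero integral is the divergence of a field in $C_c^\infty(O;\R^n)$; see \cite[Section~III.3]{Ga}. Only finitely many components meet the support of $\dv z$, so there is $\varphi_1\in C_c^\infty(\omega^\circ;\R^n)$ with $z-\varphi_1\in\cH^r$.

\step{2} (The harmonic part) Let $h\in\cK_\omega$, and let $\tilde\psi$ be given by Lemma~\ref{L_prim}. Then
\[
\int_\Omega(z-\varphi_1)\cdot h=\int_\Omega(z-\varphi_1)\cdot(h-\na\tilde\psi)=\int_{\Omega'}z\cdot(h-\na\tilde\psi)=0,
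\]
again by \eqref{flux}. Lemma~\ref{L_int} gives $\varphi_2$ such that \eqref{hyp} holds with $\varphi=\varphi_1+\varphi_2$.

\medskip
We now apply Proposition~\ref{P}. The fields $f$, $g$, $\varphi$ and the divergences of $v$ and $b$ vanish in $\Omega'$. By \eqref{wedge}, the restriction of $(v,b)$ to $\Omega'$ is a strong solution of \eqref{mhd} satisfying \eqref{ends}. This completes the proof of Theorem~\ref{T1}.

\begin{remark}
The proof uses only finitely many of the conditions \eqref{flux}, namely one for each component of $\omega^\circ$ and one for each element of a basis of $\cK_\omega$. If $\Omega$ is simply connected and $\omega^\circ$ is connected, then these hold automatically, and any two admissible states can be joined. Also, the regularity of $\Omega'$ and $\omega^\circ$ enters the construction only in deriving \eqref{hyp} from \eqref{flux}. If the extensions satisfy $b_1-b_0\in\cH_0^r$, then $\Omega'$ may be any subdomain for which $\omega$ meets every component of $\p\Omega$.
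\end{remark}

\subsection{Extension across a transversal boundary}

Here we prove Corollary~\ref{C1}. The set $\overline\Gamma=\{\rho=0\}$ is a smooth compact manifold with boundary. There is a smooth vector field $Y$, tangent to $\p\Omega$, with $Y\cdot\na\rho=1$ near $\overline\Gamma$. For small $\ell>0$, its flow identifies $\{|\rho|\leq\ell\}$ with $\overline\Gamma\times[-\ell,\ell]$, with coordinates $(y,s)$ such that $s=\rho$. In particular, $\Omega'$ and $\omega^\circ$ are Lipschitz sets.

Let $z\in H^r(\Omega')$ be divergence-free, with $z\cdot\nu=0$ on $\Sigma$. Multiply the components of $z$ in these coordinates by the Jacobian relative to the product measure. We obtain a pair $(B,\beta)\in H^r(\Gamma\times(-\ell,0))$, where $B(\cdot,s)$ is a vector field on $\overline\Gamma$ and $\beta$ is a scalar, such that
\begin{equation}\label{collar}
\dv_yB+\p_s\beta=0,\qquad B\text{ is tangent to the boundary of }\overline\Gamma .
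\end{equation}

We first extend the pair by a reflection of higher order, as is done for stream functions in \cite{KNV,R}. Choose $c_1,\dots,c_{\bar r+1}$ with $\sum_kc_k(-k)^j=1$ for $j=0,\dots,\bar r$. For $0<s<\ell_1\coloneqq\ell/(\bar r+1)$, set
\[
\beta(y,s)\coloneqq\sum_kc_k\beta(y,-ks),\qquad B(y,s)\coloneqq-\sum_kkc_kB(y,-ks).
\]
Both formulas define bounded extension operators on $L^2$ and on $H^{\bar r}$, and hence on $H^r$. They also preserve \eqref{collar}.

Next we cut the extension off. By \eqref{collar}, the integral of $\beta(\cdot,s)$ over each component of $\Gamma$ does not depend on $s$. Let $\gamma\in C_c^\infty(\Gamma)$ have the same integrals. For each $s$, solve $\Delta_y\theta=\beta(\cdot,s)-\gamma$ on $\overline\Gamma$ with the homogeneous Neumann condition, and let $W\coloneqq\na_y\theta$. The map $\beta-\gamma\mapsto W$ does not depend on $s$, and it is bounded on both $L^2(\Gamma)$ and $H^r(\Gamma)$. Since $H^r=L^2_sH^r_y\cap H^r_sL^2_y$, we have $W\in H^r(\Gamma\times(-\ell,\ell_1))$. Let $\chi\in C^\infty(\R)$ equal $1$ for $s\leq\ell_1/3$ and $0$ for $s\geq2\ell_1/3$. The pair
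\[
\big(\chi(s)B-\chi'(s)W,\ \chi(s)\beta\big)
\]
belongs to $H^r$, coincides with $(B,\beta)$ for $s<0$, and satisfies the tangency condition in \eqref{collar}. Its divergence is
\[
-\chi'(\beta-\gamma)+\chi'\beta=\chi'(s)\gamma(y),
\]
which is smooth and compactly supported in $\Gamma\times(0,\ell_1)$. Returning to the original coordinates and extending by zero to the rest of $\omega$, we obtain an extension of $z$ that satisfies \eqref{adm}. This proves the first claim.

For the duct $(0,1)\times D$, take a smooth bounded domain $\Omega$ that coincides with $\R\times D$ in the slab $-1\leq x_1\leq2$, and let $\rho=x_1(x_1-1)$. Every component of $\p\Omega$ meets $\{\rho>0\}$. Each $h\in\cZ$ is the gradient of $\psi(x)\coloneqq\int_0^{x_1}h_1(s,x_2,\dots,x_n)\dd s$. This function vanishes near $x_1=0$ and equals a constant $c$ near $x_1=1$, and every value of $c$ occurs for some $h$. If $b$ is divergence-free and tangent to the wall, then
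\[
\int_{\Omega'}b\cdot h=c\int_{\{1\}\times D}b\cdot e_1=c\int_{\Omega'}b\cdot e_1 .
\]
Thus \eqref{flux} reduces to the stated condition. \qed

\end{document}
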